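\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hc}{H^{-1/2,0}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp global well-posedness for KP-II]{Sharp global well-posedness for the KP-II equation on the cylinder and on the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
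The cylinder $\R\times\T$ is the natural domain for periodic transverse perturbations of the KdV line soliton. We prove that the KP-II equation on this domain is globally well-posed, for data of any size, in the anisotropic Sobolev space $H^{s,0}$ for every $s\ge-1/2$, the scaling critical index included. We also prove norm inflation for every $s<-1/2$. Both results hold on $\R^2$ as well.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Presentation of the problem}
The KP-II equation
\begin{equation}\label{KP2}
u_t+u_{xxx}+uu_x+\partial_x^{-1}u_{yy}=0,\qquad u(0)=\phi,
\end{equation}
goes back to the study by Kadomtsev and Petviashvili \cite{KP} of transverse perturbations of the KdV soliton $3c\cosh^{-2}(\sqrt c\,(x-ct)/2)$. This wave does not decay in $y$, but it has finite mass on the cylinder $\R_x\times\T_y$. We consider real valued data in the spaces $H^{s,0}$, with norm $\|(1-\partial_x^2)^{s/2}\phi\|_{L^2}$. The scaling symmetry
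\begin{equation}\label{scaling}
u^K(t,x,y)=K^{-2}u(K^{-3}t,K^{-1}x,K^{-2}y)
\end{equation}
singles out the critical index $s=-1/2$.

Bourgain \cite{Bo} proved global well-posedness in $L^2(\T^2)$ and $L^2(\R^2)$. On the cylinder, Molinet, Saut and Tzvetkov \cite{MST} obtained global well-posedness in $H^s(\R\times\T)$ for $s\ge0$. This is the setting of the stability theorem for the line soliton in \cite{MT}. We know of no result below $L^2(\R\times\T)$, even locally in time. On $\T^2$, Herr, Schippa and Tzvetkov \cite{HST1} proved local well-posedness for $s>-1/90$.

On $\R^2$ the local theory was developed in \cite{TT,Ha}, among other works. Hadac, Herr and Koch \cite{HHK} reached $s=-1/2$, and proved global existence for small data in the homogeneous space $\dot H^{-1/2,0}$. For large data, the best global result that we know is $s>-1/14$, by Isaza and Mej\'{\i}a \cite{IM}. The recent large data scattering theorem of Chen \cite{Ch} concerns localized data in $L^2(\R^2)$.

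In the opposite direction, Carles \cite{Ca} proved norm inflation on $\R^2$ and $\T^2$ in a range which, for the spaces $H^{s,0}$, is $s<-1$. He pointed out the gap between this range and the scaling index.

Our purpose is to find the exact threshold for global well-posedness, on $\R\times\T$ and on $\R^2$.

\subsection{Statement of the results}
Let $U(t)$ be the linear KP-II group. By a solution of \eqref{KP2} we mean a function $u$ such that $u-U(\cdot)\phi\in Y([-T,T])$ for all $T>0$, and which satisfies Duhamel's formula. The scale invariant space $Y$ and the Duhamel term are defined in Section~\ref{sec3}.

\begin{thm}\label{theo1}
Let $\M=\R\times\T$ or $\M=\R^2$, and let $s\ge-1/2$. For every real valued $\phi\in H^{s,0}(\M)$, the problem \eqref{KP2} has a unique global solution $u$, and $u\in C(\R;H^{s,0}(\M))$. For every $T>0$ the map $\phi\mapsto u$ is locally Lipschitz from $H^{s,0}$ to $C([-T,T];H^{s,0})$, and it is Lipschitz on bounded sets if $s>-1/2$. Moreover $\sup_{t\in\R}\|u(t)\|_{\Hc}<\infty$, and for $-1/2<s<0$,
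\begin{equation}\label{unif}
\sup_{t\in\R}\|u(t)\|_{H^{s,0}}\le C_s\big(1+\|\phi\|_{H^{s,0}}\big)^{\frac{2|s|}{1-2|s|}}\|\phi\|_{H^{s,0}} .
\end{equation}
\end{thm}

These solutions are limits of smooth solutions, so for $\phi\in L^2$ they coincide with those of \cite{Bo,MST}. The next statement shows that the range of $s$ is optimal.

\begin{thm}\label{theo2}
Let $\M=\R\times\T$ or $\M=\R^2$, and let $s<-1/2$. There exist smooth solutions $u_n$ of \eqref{KP2} and times $t_n\to0$ such that
\[
\|u_n(0)\|_{H^{s,0}}\to0,\qquad \|u_n(t_n)\|_{H^{s,0}}\to\infty .
\]
\end{thm}

The local theory follows the scheme of \cite{HHK}. On the cylinder it requires an $L^4$ Strichartz estimate with no loss of derivatives. An estimate with an $\eps$ loss was obtained by decoupling in \cite{HST2}. We remove the loss by measuring semi-algebraic sets, a method developed for Schr\"odinger equations in \cite{DWWZ,DFZ} and applied to the Zakharov--Kuznetsov equation in \cite{BHWY}.

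The global theory rests on a conserved quantity comparable to $\|u\|_{\Hc}^2$. For one dimensional integrable equations, such quantities were built from perturbation determinants by Killip, Vi\c san and Zhang \cite{KVZ}; see also \cite{KT}. Here we use the heat operator of the KP-II Lax pair \cite{Dr}, with a spectral parameter chosen so that its symbol vanishes at two points of $\R^2$. We then integrate the logarithm of the determinant over a drift parameter. The terms of order three and higher become integrable in this parameter after a conjugation, which is a linearized form of the Miura transform used in \cite{MT,Po}.

\begin{rem}
On the cylinder, Theorem \ref{theo1} covers all $\Hc$ perturbations of KdV solitons and multi-solitons. The paper \cite{MST} also treats $L^2(\R^2)$ perturbations of a line soliton on the plane. We do not lower the regularity in that setting.
\end{rem}

\subsection{Organization of the paper}
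Section \ref{sec2} contains the linear and bilinear estimates, and Section \ref{sec3} the local theory for small data. The conservation law is constructed in Section \ref{sec4}. Theorems \ref{theo1} and \ref{theo2} are proved in Sections \ref{sec5} and \ref{sec6}.

\subsection{Notations}
Since \eqref{scaling} changes the period, we work on $\M_\lambda=\R\times(\R/2\pi\lambda\Z)$ for $1\le\lambda<\infty$, and on $\M_\infty=\R^2$. \emph{Implicit constants never depend on $\lambda$.} The frequency is $\zeta=(\xi,q)\in\R\times\lambda^{-1}\Z$, with measure $d\zeta=(2\pi)^{-2}\lambda^{-1}d\xi\sum_q$, or $(2\pi)^{-2}d\xi\,dq$ if $\lambda=\infty$. Thus $\|f\|_2=\|\hat f\|_{L^2(d\zeta)}$. We write $\mes$ for this measure, $|\cdot|$ for Lebesgue measure, and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. We set
\[
\theta=q/\xi,\qquad \omega(\zeta)=\xi^3-q^2/\xi,\qquad U(t)=e^{it\omega(D)} .
\]
For $N\in2^{\Z}$, $P_N$ and $P_{<N}$ are the projections on $N\le|\xi|<2N$ and on $|\xi|<N$, and $u_N=P_Nu$. The norms $\|\cdot\|$ and $\|\cdot\|_{\fS_p}$ are the operator and Schatten norms on $L^2$.

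A function $\phi$ is a \emph{smooth datum} if it is real and $\phi,\partial_x^{-1}\phi\in H^\infty$. Such data are dense in $H^{s,0}$. By \cite{Bo} and \cite[Theorem 1.1]{MST}, they generate global solutions in $C(\R;H^\infty)$, and Duhamel's formula gives $\partial_x^{-1}u\in C(\R;H^\infty)$. We call these \emph{smooth solutions}.

\section{Linear and bilinear estimates}\label{sec2}
\begin{pro}\label{pro1}
For $1\le\lambda\le\infty$,
\begin{equation}\label{L4}
\|U(t)f\|_{L^4([0,1]\times\M_\lambda)}\lesssim\|f\|_2 .
\end{equation}
Let $M\le2^{-5}N$ and $L\ge1$, and let $v\in L^2(\R\times\M_\lambda)$ have Fourier support in $|\tau-\omega(\zeta)|\le L$. Then
\begin{equation}\label{bil1}
\|v_N\,U(t)f_M\|_{L^2(\R\times\M_\lambda)}\lesssim L^{1/2}(M/N)^{1/4}\|f\|_2\|v\|_2 .
\end{equation}
If in addition $M\le1\le N$, then
\begin{equation}\label{bil2}
\|v_N\,U(t)f_M\|_{L^2(\R\times\M_\lambda)}\lesssim L^{3/8}M^{1/2}\langle MN^2\rangle^{-1/8}\|f\|_2\|v\|_2 .
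\end{equation}
\end{pro}

\subsection{Three lemmas on measures}
We call a set \emph{tame} if it is a Boolean combination of a bounded number of polynomial inequalities of bounded degree. All sets measured in this section are tame, and so they meet each line in a bounded number of intervals. The first lemma is a version of the one used in \cite{DWWZ,DFZ}.

\begin{lem}\label{le1}
Let $E\subset\R^2$ be tame, with bounded projection on the $\xi$ axis, and let $E_q=\{\xi:(\xi,q)\in E\}$. Then $\mes E\lesssim|E|+\sup_q|E_q|$.
\end{lem}
\begin{proof}
The condition $|E_q|>a$ says that $E_q$ contains a bounded number of disjoint intervals of total length greater than $a$. By the Tarski--Seidenberg theorem, the set $J_a$ of such $q$ is a union of a bounded number of intervals. Hence $\lambda^{-1}\#(J_a\cap\lambda^{-1}\Z)\le|J_a|+C$. Integrate over $0<a<\sup_q|E_q|$.
\end{proof}

The second lemma is elementary.
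\begin{lem}\label{le2}
Let $k\in\{1,2\}$, and let $F$ be smooth with $|F^{(k)}|\ge a$ on an interval. The subset where $|F-\tau|\le L$ consists of at most two intervals, of length $O((L/a)^{1/k})$.
\end{lem}

Fix $\zeta^0$, and put $\zeta'=\zeta^0-\zeta$ and $\Psi(\zeta)=\omega(\zeta)+\omega(\zeta')$. With $c=3\xi^2+\theta^2$, and with primes denoting values at $\zeta'$, we have
\begin{gather}
\partial_q\Psi=-2(\theta-\theta'),\qquad(\partial_\xi+\theta\partial_q)\Psi=3(\xi^2-\xi'^2)-(\theta-\theta')^2,\label{d1}\\
\partial_\xi\Psi=c-c',\qquad\partial_\xi^2\Psi=12(\xi+\xi')-\frac{2c}{\xi}-\frac{2c'}{\xi'},\label{d2}\\
\xi^0\theta-q^0=\xi'(\theta-\theta').\label{d3}
\end{gather}
Set $d(\zeta,\zeta')=\big||\xi|-|\xi'|\big|+|\theta-\theta'|$.

\begin{lem}\label{le3}
Let $E\subset\{|\Psi-\tau|\le1\}$ be tame, and let $I,J$ be intervals. Suppose that on $E$ we have $|\xi|\lesssim M$, $|\xi'|\gtrsim N$, $d(\zeta,\zeta')\ge r$ and $\xi\in I$, and that $\theta\in J$ whenever $|\theta-\theta'|\le r/2$. Then
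\[
|E|\lesssim\frac{|I|}{r}+\frac{M|J|}{Nr}.
\]
\end{lem}
\begin{proof}
Where $|\theta-\theta'|>r/2$, fix $\xi$ and use the first identity in \eqref{d1}. This gives the first term. Elsewhere $|\theta-\theta'|\le r/2\le||\xi|-|\xi'||$, so the second expression in \eqref{d1} has modulus at least $r(|\xi|+|\xi'|)$. It is the derivative of $\Psi$ in $\xi$ at fixed $\theta$. Since $d\xi\,dq=|\xi|\,d\xi\,d\theta$, we get the second term.
\end{proof}

\subsection{Proof of \eqref{bil1} and \eqref{bil2}}
By the Cauchy--Schwarz inequality, the square of the best constant is bounded by the supremum in $(\tau,\zeta^0)$ of the measure of
\[
E^L=\{\zeta:\ M\le|\xi|<2M,\ N\le|\xi'|<2N,\ |\Psi-\tau|\le L\}.
\]
We first take $L=1$. By \eqref{d3}, Lemma \ref{le3} applies with $r=N/2$, $|I|\lesssim M$ and $|J|\lesssim N$. Thus $|E^1|\lesssim M/N$.

On a line $q=\mathrm{const}$, either $|\partial_\xi\Psi|\ge N^2$ or $|c-c'|<N^2$. In the second case $c\ge2N^2$ and $c'\le3c/2$, so \eqref{d2} gives
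\[
|\partial_\xi^2\Psi|\ge\frac cM-\frac{3c}{N}-25N\ge\frac{N^2}{M}.
\]
By Lemma \ref{le2}, the sections have measure $\lesssim\min(M,N^{-2}+M^{1/2}/N)$, which is $\lesssim\min(M,M^{1/2}/N)$. Covering $[\tau-L,\tau+L]$ by unit intervals and using Lemma \ref{le1}, we obtain
\[
\mes E^L\lesssim L\big(M/N+\min(M,M^{1/2}/N)\big)\lesssim L(M/N)^{1/2}.
\]
This proves \eqref{bil1}.

If $M\le1\le N$, the same bound gives $\mes E^L\lesssim LM(MN^2)^{-1/2}$. Since $|\partial_q^2\Psi|\sim1/M$, counting $q$ at fixed $\xi$ gives also
\[
\mes E^L\lesssim M(1+(ML)^{1/2})\lesssim ML^{1/2}.
\]
We use the last bound if $MN^2\le1$, and the geometric mean of the two otherwise. This proves \eqref{bil2}.\qed

\subsection{Proof of \eqref{L4}}
By the Littlewood--Paley inequality in $x$, a finite splitting and complex conjugation, we may suppose that $N\le\xi\le9N/8$ on the support of $\hat f$. Majorize $\mathbf 1_{[0,1]}$ by a Schwartz function with Fourier support in $[-1,1]$. It then suffices to bound the integral of $\prod_{j=1}^4|\hat f(\zeta_j)|$ over the set
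\[
\zeta_1+\zeta_2=\zeta_3+\zeta_4,\qquad|\omega(\zeta_1)+\omega(\zeta_2)-\omega(\zeta_3)-\omega(\zeta_4)|\le1 .
\]
We divide this set into regions. In each region we split the four frequencies into two pairs, and show that when either pair is fixed, the other ranges over a set of measure $O(1)$. The Cauchy--Schwarz inequality then gives the bound $\|f\|_2^4$. Let
\[
h=\xi_1-\xi_3=\xi_4-\xi_2,\qquad h'=\xi_1-\xi_4=\xi_3-\xi_2,\qquad d_{ij}=d(\zeta_i,\zeta_j).
\]

\noindent{\bf A.} $\min(|h|,|h'|)\le1$ and $\max(|h|,|h'|)\ge4$. Exchanging $\zeta_3$ and $\zeta_4$ if necessary, we assume $|h'|\le1$. We use the pairs $\{1,2\}$ and $\{3,4\}$.

Fix $\zeta_1,\zeta_2$ and take $(\zeta,\zeta')=(\zeta_4,\zeta_3)$. Then $|\xi_4-\xi_1|\le1$ and $|\xi_3-\xi_4|=|h-h'|\ge3$. By \eqref{d3} and Lemma \ref{le3} with $r=1$, the area is $O(1)$. The sections have length at most $2$, so Lemma \ref{le1} applies. The argument with $\zeta_3,\zeta_4$ fixed is the same, since $|\xi_1-\xi_2|=|h+h'|\ge3$.

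\smallskip
\noindent{\bf B.} The complement of A. By the same symmetry we assume
\[
d_{14}+d_{23}\le d_{13}+d_{24}=:\rho .
\]
We use the pairs $\{1,3\}$ and $\{2,4\}$. The region is invariant under $(1,3)\leftrightarrow(2,4)$, so it is enough to fix $\zeta_1\ne\zeta_3$ and to take $(\zeta,\zeta')=(\zeta_4,-\zeta_2)$.

The relation $q_1-q_3=q_4-q_2$ can be written
\[
\xi_1\big[(\theta_1-\theta_3)-(\theta_4-\theta_2)\big]=h(\theta_2-\theta_3)-h'(\theta_4-\theta_2).
\]
As $|h|,|h'|\le N/8$, it follows that $|d_{13}-d_{24}|\le\rho/4$. With $r=d_{13}/2$ we deduce $d_{24}\ge r$ and $d_{14}\le6r$. Lemma \ref{le3} applies with $|I|=|J|=12r$, and the area is $O(1)$.

It remains to bound the sections. If $|h|\le1$, then $|h'|<4$ and they have length at most $8$. If $|h|>1$, then $N>8$, and \eqref{d2} gives
\[
\partial_\xi^2\Psi=h\Big(12+\frac{2c_2}{\xi_2\xi_4}\Big)-\frac2{\xi_4}\,\partial_\xi\Psi .
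\]
Thus $|\partial_\xi\Psi|\ge1$ or $|\partial^2_\xi\Psi|\ge10$ at each point, and the sections have measure $O(1)$ by Lemma \ref{le2}. This completes the proof of Proposition \ref{pro1}.\qed

\section{Local well-posedness for small data}\label{sec3}
\subsection{A bilinear estimate for the Duhamel term}
For a compact interval $I$ and a right continuous $u:I\to L^2$, extended by zero, let
\[
\|u\|_{\V}^2=\sup_{t\in I}\|u(t)\|_2^2+\sup_{t_0<\dots<t_n\in I}\sum_j\|U(-t_j)u(t_j)-U(-t_{j-1})u(t_{j-1})\|_2^2 .
\]
The space $Y^s(I)$ consists of the functions $w=\sum_Nw_N$ with each $w_N\in C(I;L^2)$ and
\[
\|w\|_{Y^s}^2=\sum_{N\in2^{\Z}}\langle N\rangle^{2s+1}N^{-1}\|w_N\|_{\V}^2<\infty .
\]
It embeds in $C(I;H^{s,0})$. The norm of $Y=Y^{-1/2}$ is invariant under \eqref{scaling} for dyadic $K$. On $I=[0,1]$ we set
\[
\|u\|_{X^s}=\|u(0)\|_{H^{s,0}}+\|u-U(\cdot)u(0)\|_{Y^s},\qquad X=X^{-1/2}.
\]
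Duhamel's formula for \eqref{KP2} is $u=U(\cdot)\phi-\frac12\cI(u,u)$, where
\[
\cI(u,v)=\lim_{N\to\infty}\int_0^tU(t-t')\partial_x(P_{<N}u\,P_{<N}v)\,dt' .
\]

\begin{pro}\label{pro2}
Let $s\ge-1/2$ and $u,v\in X^s$. The limit above exists in $Y^s$, and
\[
\|\cI(u,v)\|_{Y^s}\le C_s\big(\|u\|_{X^s}\|v\|_X+\|u\|_X\|v\|_{X^s}\big).
\]
\end{pro}

Let $Q_{<L}$ be the multiplier $\chi((\tau-\omega)/L)$, where $\chi$ is smooth, even, supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let $Q_{\ge L}=1-Q_{<L}$. We use two facts from \cite[Section 2]{HHK}, which concern Hilbert space valued functions of finite $2$-variation. First,
\begin{equation}\label{mod}
\|Q_{\ge L}u\|_{L^2(\R\times\M_\lambda)}\lesssim L^{-1/2}\|u\|_{\V}.
\end{equation}
Second, if $\|u\|_\V\le1$, then $u=\sum_{n\ge0}u^{(n)}$, where $U(-t)u^{(n)}(t)$ is a step function with $O(4^n)$ steps and values of norm $O(2^{-n})$.

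\begin{lem}\label{le4}
Let $u,v$ be supported in time intervals of length one. Then
\begin{equation}\label{V1}
\|u\|_{L^4}\lesssim\|u\|_\V,\qquad\|u_Mv_N\|_{L^2}\lesssim(M/N)^{1/8}\|u\|_\V\|v\|_\V\quad(M\le N).
\end{equation}
If $M\le1\le N$ and $M\le2^{-5}N$, then
\begin{equation}\label{V2}
\|v_N\,U(t)f_M\|_{L^2}\lesssim M^{1/2}\langle MN^2\rangle^{-1/8}\|f\|_2\|v\|_\V .
\end{equation}
These bounds persist if $Q_{<L}$ is applied to $u$ or $v$ on the left hand sides.
\end{lem}
\begin{proof}
Normalize $u$ and $v$. By \eqref{L4}, $\|u^{(n)}\|_{L^4}\lesssim2^{-n/2}$. This gives the first bound, and the second when $M\sim N$.

If $M\le2^{-5}N$, apply \eqref{bil1} with $L=1$ to a free wave multiplied by a time cutoff with Fourier support in $[-1,1]$. Summing over the steps, we find
\[
\|u^{(n)}_Mv^{(m)}_N\|_{L^2}\lesssim\min\big((M/N)^{1/4},2^{-(n+m)/2}\big).
\]
The sum over $n,m$ is $O((M/N)^{1/8})$.

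For \eqref{V2}, decompose $v$ dyadically in modulation $L\ge1$ and use \eqref{bil2} and \eqref{mod}. Finally, $Q_{<L}u$ is the integral of $U(a)u(\cdot-a)$ against $L\check\chi(La)\,da$. The last assertion follows from Minkowski's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{pro2}}
Since $P_{<N}u\to u$ in $X^s$, we may assume that $u$ and $v$ have bounded $\xi$ frequency. They are then in $L^4$ by \eqref{L4} and \eqref{V1}. Testing against step functions gives
\begin{equation}\label{dual}
\|P_N\cI(u,v)\|_\V\lesssim N\sup_{\|g\|_\V\le1}\Big|\int uvg_N\Big| .
\end{equation}
When $\zeta_1+\zeta_2+\zeta_3=0$ we have Bourgain's inequality
\[
|\omega(\zeta_1)+\omega(\zeta_2)+\omega(\zeta_3)|=3|\xi_1\xi_2\xi_3|+\frac{(\xi_1q_2-\xi_2q_1)^2}{|\xi_1\xi_2\xi_3|}\ge3|\xi_1\xi_2\xi_3| .
\]
Hence, if $f_j=P_{N_j}f_j$ and $L=N_1N_2N_3/2$,
\begin{multline}\label{split}
\int f_1f_2f_3=\int(Q_{\ge L}f_1)f_2f_3+\int(Q_{<L}f_1)(Q_{\ge L}f_2)f_3\\
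+\int(Q_{<L}f_1)(Q_{<L}f_2)(Q_{\ge L}f_3).
\end{multline}
Each element of $X^s$ is the sum of a function in $Y^s$ and a free wave $z=U(t)f$ with $f=P_{<1}u(0)$. We consider three kinds of products.

\smallskip
\noindent{\bf 1.} \emph{Both factors are in $Y^s$.} We claim that
\begin{equation}\label{tri}
\sum_{N_1,N_2,N_3}\Big|\int u_{N_1}v_{N_2}g_{N_3}\Big|\lesssim\|u\|_Y\|v\|_Y\|g\|_Y .
\end{equation}
By symmetry we may take $N_1\le N_2\le N_3$, so that $N_2\sim N_3=:N$. By \eqref{mod}, orthogonality and \eqref{V1}, the sum over $N_1$ of the first terms in \eqref{split} is at most a constant times
\[
\sum_{N_1}N_1^{-1/2}N^{-1}\|u_{N_1}\|_\V\|P_{N_1}(v_{N_2}g_{N_3})\|_{L^2}\lesssim\|u\|_Y\,N^{-1}\|v_{N_2}\|_\V\|g_{N_3}\|_\V .
\]
The other two terms are bounded by a constant times
\[
(N_1/N)^{1/8}N_1^{-1/2}N^{-1}\|u_{N_1}\|_\V\|v_{N_2}\|_\V\|g_{N_3}\|_\V,
\]
and their sum over $N_1$ obeys the same bound. The Cauchy--Schwarz inequality in $N$ gives \eqref{tri}.

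Together with \eqref{dual}, this proves the estimate for $s=-1/2$. For larger $s$, use $\langle N_3\rangle^{s+1/2}\lesssim\langle N_1\rangle^{s+1/2}+\langle N_2\rangle^{s+1/2}$, which holds for every nonzero term.

\smallskip
\noindent{\bf 2.} \emph{One factor is $z$ and the other has frequency $|\xi|<32$.} Both factors are bounded in $L^4$, and only outputs $N\lesssim1$ occur. By \eqref{dual}, $N^{-1/2}\|P_N\cI\|_\V$ is bounded by $N^{1/2}$ times the product of the $L^4$ norms. This is summable.

\smallskip
\noindent{\bf 3.} \emph{The factors are $z$ and $w_N$, with $N\ge32$.} The output frequency $N'$ lies in $\{N/2,N,2N\}$. We write $z=\sum_{M<1}z_M$, and we do not truncate $z$ in time.

If $MN^2\le1$, then \eqref{V2} gives
\[
\Big|\int z_Mw_Ng_{N'}\Big|\lesssim M^{1/2}\|f\|_2\|w_N\|_\V\|g\|_\V .
\]
If $MN^2>1$, we use \eqref{split}, whose first term vanishes. By \eqref{mod} and \eqref{V2}, the same bound holds with $M^{1/2}$ replaced by $N^{-1}(MN^2)^{-1/8}$. The sum of these factors over $M$ is $O(N^{-1})$. Thus $\|P_{N'}\cI(z,w_N)\|_\V\lesssim\|f\|_2\|w_N\|_\V$, which suffices.\qed

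\medskip
The contraction principle now gives the following.
\begin{coro}\label{coro1}
For each $s\ge-1/2$ there is $\delta_s>0$, independent of $\lambda$, with the following property. If $\phi\in H^{s,0}(\M_\lambda)$ and $\|\phi\|_{\Hc}\le\delta_s$, then \eqref{KP2} has exactly one solution on $[0,1]$ with $\|u\|_X\le2\delta_s$. It satisfies $\|u\|_{X^s}\le2\|\phi\|_{H^{s,0}}$. Two such solutions satisfy
\[
\|u_1-u_2\|_{X^s}\le C_s\big(1+\|\phi_1\|_{H^{s,0}}+\|\phi_2\|_{H^{s,0}}\big)\|\phi_1-\phi_2\|_{H^{s,0}} .
\]
\end{coro}

\section{A conservation law at the critical regularity}\label{sec4}
\begin{pro}\label{pro3}
There exist $\lambda_0,\delta_*,C_*>0$ such that, for $\lambda_0\le\lambda\le\infty$, every smooth solution on $\M_\lambda$ with $\|u(0)\|_{\Hc}\le\delta_*$ satisfies
\[
\sup_{t\in\R}\|u(t)\|_{\Hc}\le C_*\|u(0)\|_{\Hc}.
\]
\end{pro}

Until Subsection \ref{sub45} we assume $\lambda<\infty$. We replace $u$ by $-\frac16u(t,x,y/\sqrt3)$ and rename the period. The equation becomes
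\begin{equation}\label{KPn}
u_t+u_{xxx}-6uu_x+3\partial_x^{-1}u_{yy}=0 .
\end{equation}

\subsection{The heat operator}
For $\alpha\in\R$ and $\mu=-\beta^2+i\nu$, with $1\le\beta\le\sqrt2$ and $0\le\nu\le1$, let
\[
\cL=\partial_y-2\alpha\partial_x-\partial_x^2+\mu .
\]
Its symbol is $p(\zeta)=i\eta+\xi^2+\mu$, where $\eta=q-2\alpha\xi$. We keep the zeros of $p$ away from $\R\times\lambda^{-1}\Z$ by restricting $(\alpha,\mu)$ to the set $\Sigma$ where
\[
\operatorname{dist}(\pm2\alpha\beta-\nu,\lambda^{-1}\Z)\ge\frac1{16\lambda}\quad\text{for both signs}.
\]
For every $(\alpha,\beta)$, the allowed values of $\nu$ have measure at least $1/2$. From now on $(\alpha,\mu)\in\Sigma$, and the constants in $\lesssim$ do not depend on $(\alpha,\mu)$.

Let $[\zeta]=(1+\xi^2+|\eta|)^{1/2}$. This weight is subadditive, and $\mes\{[\zeta]\le R\}\lesssim R^3$. It follows that
\begin{equation}\label{conv}
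\int[\zeta_1]^{-2}[\zeta-\zeta_1]^{-2}d\zeta_1\lesssim[\zeta]^{-1}.
\end{equation}
We also have
\begin{equation}\label{vol}
\mes\{|p|\le\rho\}\lesssim\rho^2\qquad(\rho>0).
\end{equation}
Indeed, on this set $|\xi\mp\beta|\le\rho$ for one of the signs, and $|\eta+\nu|\le\rho$. Hence $|q\mp2\alpha\beta+\nu|\le(1+2|\alpha|)\rho$. By the definition of $\Sigma$, there are $O(\lambda\langle\alpha\rangle\rho)$ such values of $q$, and none if $\rho$ is small enough. For each of them, $\xi$ lies in an interval of length $O(\rho/\langle\alpha\rangle)$. This proves \eqref{vol}.

We identify Fourier multipliers with their symbols, and define
\begin{gather*}
\Lambda=[\zeta]^{-1},\qquad\Pi=\mathbf 1_{[\zeta]\le4},\qquad\Pi^\perp=1-\Pi,\qquad S=\Pi|p|^{-1/2},\\
\Gamma=S+\Pi^\perp\Lambda,\qquad\Gamma'=S+\Pi^\perp\Lambda^2,\qquad G_j=(\cL+3j)^{-1}\quad(j=0,1,2).
\end{gather*}
One has $|p|\sim[\zeta]^2$ when $[\zeta]>4$, and $|p+3j|\sim[\zeta]^2$ everywhere when $j=1,2$. Therefore
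\begin{equation}\label{fact}
G_j=\Gamma\Theta\Gamma,\qquad G_j-G_{j+1}=\Gamma'\Theta\Gamma',
\end{equation}
where each $\Theta$ denotes a multiplier of norm $O(1)$.

\begin{lem}\label{le5}
For any function $f$, viewed as a multiplication operator where appropriate,
\[
\|f\Lambda\|\lesssim\|f\|_3\lesssim\|[\zeta]^{1/2}\hat f\|_2,\qquad\|f\Gamma'\|_{\fS_2}+\|SfS\|_{\fS_3}\lesssim\|f\|_2 .
\]
\end{lem}
\begin{proof}
The symbol $\Lambda$ is in $L^{3,\infty}(d\zeta)$. By the H\"older and Hausdorff--Young inequalities in Lorentz spaces, $\Lambda:L^2\to L^6$ and $\Lambda^{1/2}:L^2\to L^3$ are bounded. This proves the first two bounds. By \eqref{vol}, $S\in L^{4,\infty}(d\zeta)$. Since $S$ has support of bounded measure, $\Gamma'\in L^2(d\zeta)$, which gives the Hilbert--Schmidt bound.

The last bound is a case of Cwikel's theorem \cite{Cw}. We recall the proof to exhibit its uniformity. Let $\|f\|_2=1$ and $h=|f|^{1/2}$. Split $h=\sum h_j$ and $S=\sum S_l$ according to the sets $2^j\le h<2^{j+1}$ and $2^l\le S<2^{l+1}$. By orthogonality, $\|\sum_{j+l=n}h_jS_l\|\lesssim2^n$. So the sum over $j+l\le m$ has norm $O(2^m)$. The rest has squared Hilbert--Schmidt norm at most
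\[
\int h^2\int_{S>2^m/h}S^2\,d\zeta\,dx\,dy\lesssim4^{-m}.
\]
Thus $hS$ has $O(2^{-4m})$ singular values larger than $C2^m$. It is therefore bounded in $\fS_6$, and $SfS$ is bounded in $\fS_3$.
\end{proof}

\subsection{A regularized determinant}
A differential operator is called \emph{regular} if its coefficients are in $H^\infty$. We count $\partial_x$ as of order one and $\partial_y$ as of order two. The kernel of a regular operator $W$ on the Fourier side is denoted by $\widehat W(\zeta,\zeta')$. Let $(\kappa_0,\kappa_1,\kappa_2)=(1,-2,1)$ and
\begin{gather*}
\Delta(\zeta_1,\dots,\zeta_n)=\sum_{j=0}^2\kappa_j\prod_{l=1}^n\frac1{p(\zeta_l)+3j},\\
\cT(W_1,\dots,W_n)=\int\Delta(\zeta_1,\dots,\zeta_n)\prod_{l=1}^n\widehat W_l(\zeta_l,\zeta_{l+1})\,d\zeta_1\cdots d\zeta_n,\qquad\zeta_{n+1}=\zeta_1 .
\end{gather*}
This is the trace of $\sum_j\kappa_jG_jW_1\cdots G_jW_n$. Taking a second difference in the spectral parameter is the Pauli--Villars regularization.

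For fixed $(\lambda,\alpha,\mu)$, the function $|p|$ is bounded below, and
\[
|\Delta|\le C\Big(\sum_l[\zeta_l]^{-4}\Big)\prod_l[\zeta_l]^{-2}.
\]
We have $[\zeta]\le2[\zeta'][\zeta-\zeta']$ and $[\zeta]^{-4}\in L^1$. So the integral converges absolutely when $n\ge2$ and the sum of the orders of the $W_l$ is at most $2n$. It is invariant under cyclic permutations. For $n=1$ we use the same formula for operators of order at most one with $L^1$ coefficients. For a function $b\in L^1$ it gives
\[
\cT(b)=\gamma\int b\,dx\,dy,\qquad\gamma=\int\Delta(\zeta)\,d\zeta .
\]

Suppose that $n\ge2$ and that all $W_l$ have order at most one. Telescoping the differences and using \eqref{fact}, we write $\cT(W_1,\dots,W_n)$ as a signed sum of $2n$ terms. Up to a cyclic permutation of the $W_l$, each has the form
\begin{equation}\label{rep}
\operatorname{tr}\big[\Theta(\Gamma'W_1\Gamma)\,\Theta(\Gamma W_2\Gamma)\cdots\Theta(\Gamma W_{n-1}\Gamma)\,\Theta(\Gamma W_n\Gamma')\big].
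\end{equation}
For fixed parameters, the first and last factors are Hilbert--Schmidt by \eqref{conv}, and the others are bounded. Hence there is an absolute constant $c_0>0$ such that, for $V$ regular of order at most one with $\|\Gamma V\Gamma\|\le c_0$, the series
\[
F(V)=\sum_{n\ge2}\frac{(-1)^{n+1}}n\cT_n(V),\qquad\cT_n(V)=\cT(V,\dots,V),
\]
converges geometrically. So does any series obtained by replacing one $V$ in each term by a fixed regular operator of order at most one.

\begin{lem}\label{le6}
Let $V(r)$ be a $C^1$ family of such operators. Suppose that
\[
\dot V=[B_0+B,\cL+V],
\]
where $B$ is regular of order at most one. Suppose also that either $B_0=0$, or $V$ has order zero and $B_0$ is a cubic polynomial in $\partial_x$. Then
\[
\frac d{dr}F(V)=-\cT([B,V]).
\]
\end{lem}
\begin{proof}
We have $\frac1n\frac d{dr}\cT_n(V)=\cT(V,\dots,V,\dot V)$. The term $[B_0,V]$ contributes zero: averaging over cyclic permutations produces the factor $\sum_l(B_0(\zeta_l)-B_0(\zeta_{l+1}))=0$.

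Let $a_n=\cT(V,\dots,V,[B,V])$, with $n$ entries. The kernel of $[B,\cL]$ at $(\zeta_n,\zeta_1)$ is $\widehat B(\zeta_n,\zeta_1)(p(\zeta_1)-p(\zeta_n))$, and
\[
(p(\zeta_1)-p(\zeta_n))\Delta(\zeta_1,\dots,\zeta_n)=\Delta(\zeta_2,\dots,\zeta_n)-\Delta(\zeta_1,\dots,\zeta_{n-1}).
\]
Both resulting integrals converge absolutely, since their total order is at most $-n-2$. Integrating out $\zeta_1$ in the first and $\zeta_n$ in the second shows that $[B,\cL]$ contributes $a_{n-1}$. Thus the derivative of $F$ is $\sum_{n\ge2}(-1)^{n+1}(a_n+a_{n-1})=-a_1$.
\end{proof}

\begin{lem}\label{le7}
For a smooth datum $u$ one has $\|\Gamma u\Gamma\|\lesssim\|u\|_{\Hc}$. If $u(t)$ is a smooth solution of \eqref{KPn}, then $F(u(t))$ is constant as long as $\|u(t)\|_{\Hc}$ stays below a small absolute constant.
\end{lem}
\begin{proof}
By \eqref{conv}, $\|\Lambda u\Lambda\|_{\fS_2}^2\lesssim\int[\zeta]^{-1}|\hat u|^2$. Also $\|Su\Lambda\|_{\fS_2}^2\lesssim\int[\zeta]^{-2}|\hat u|^2$, because $S\in L^2$ is supported in $[\zeta]\le4$. Finally $SuS=S(P_{<8}u)S$, to which Lemma \ref{le5} applies. Since $[\zeta]\ge\langle\xi\rangle$, the first assertion follows.

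A direct computation shows that \eqref{KPn} is the Lax equation $u_t=[B_0+B,\cL+u]$, with
\[
B_0=-4(\partial_x+\alpha)^3,\qquad B=6u(\partial_x+\alpha)+3u_x+3\partial_x^{-1}u_y .
\]
Here $[B,u]=6uu_x$ has integral zero, so Lemma \ref{le6} gives the second assertion.
\end{proof}

\subsection{The terms of order three and higher}
For a smooth datum $u$, set
\[
\eps=\|u\|_{\Hc},\qquad\sigma=\frac\eta\xi=\theta-2\alpha,\qquad\cN^2=\int\frac{|\hat u(\zeta)|^2}{\langle\xi\rangle^2+\sigma^2}\,d\zeta .
\]
Then
\begin{equation}\label{Nint}
\cN\le\eps,\qquad\int_\R\cN^2\,d\alpha=\frac\pi2\,\eps^2 .
\end{equation}

\begin{lem}\label{le8}
If $\eps$ is below a small absolute constant, then $|F(u)+\frac12\cT_2(u)|\lesssim\eps\cN^2$.
\end{lem}
\begin{proof}
{\bf 1.} \emph{Conjugation.} Define $\varphi,v,g\in H^\infty$ by
\[
\hat\varphi=-\mathbf 1_{|\sigma|>\langle\xi\rangle}\frac{\hat u}{i\eta},\qquad v=\varphi_x,\qquad\hat g=\mathbf 1_{|\sigma|\le\langle\xi\rangle}\frac{\hat u}{1+i\xi}.
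\]
With $\varrho^2=\langle\xi\rangle^2+\sigma^2$, we have $|\hat v|+|\hat g|\lesssim|\hat u|/\varrho$ and $[\zeta]\lesssim\varrho$. By Lemma \ref{le5},
\begin{equation}\label{vg}
\|v\|_2+\|g\|_2\lesssim\cN,\qquad\|v\|_3+\|g\|_3\lesssim\eps .
\end{equation}
Since $u+\varphi_y-2\alpha\varphi_x=g+g_x$, we find
\[
V(r):=e^{-r\varphi}(\cL+u)e^{r\varphi}-\cL=(1-r)u+rV_1-r^2v^2,
\]
where
\[
V_1=g+\partial_x\circ g-g\partial_x-v\partial_x-\partial_x\circ v .
\]

\smallskip
\noindent{\bf 2.} \emph{Operator bounds.} For $W=V_1$ and for $W=v^2$, we claim that
\begin{equation}\label{W1}
\|\Lambda W\Lambda\|\lesssim\eps,\qquad\|\Gamma'W\Lambda\|_{\fS_2}+\|\Lambda W\Gamma'\|_{\fS_2}+\|SWS\|_{\fS_3}\lesssim\cN .
\end{equation}
The operator $V_1$ is a sum of terms $f$, $f\partial_x$ and $\partial_x\circ f$, with $f\in\{g,v\}$. The multipliers $\partial_x\Lambda$ and $\partial_x\Pi$ are bounded. So, up to taking adjoints, all the bounds for $V_1$ follow from Lemma \ref{le5} and \eqref{vg}, with one exception. It is
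\[
\|\Gamma'\partial_x\circ f\Lambda\|_{\fS_2}^2\lesssim\int|\hat f(\zeta)|^2\int\frac{S(\zeta_1)^2+[\zeta_1]^{-2}}{[\zeta_1-\zeta]^2}\,d\zeta_1d\zeta\lesssim\|f\|_2^2,
\]
which follows from \eqref{conv}. For $v^2$ we split the product and obtain the stronger bounds
\begin{equation}\label{W2}
\|\Lambda v^2\Lambda\|\lesssim\eps^2,\qquad\|\Gamma'v^2\Lambda\|_{\fS_2}\lesssim\eps\cN,\qquad\|\Gamma'v^2\Gamma'\|_{\fS_1}\lesssim\cN^2 .
\end{equation}
This proves \eqref{W1}. Inserting $\Pi+\Pi^\perp$ on both sides, we deduce
\begin{equation}\label{W3}
\|\Gamma W\Gamma\|\lesssim\eps,\qquad\|\Gamma'W\Gamma\|_{\fS_3}+\|\Gamma W\Gamma'\|_{\fS_3}\lesssim\cN .
\end{equation}

\smallskip
\noindent{\bf 3.} \emph{Invariance.} By \eqref{W3} and Lemma \ref{le7}, $\|\Gamma V(r)\Gamma\|\le c_0$ for $0\le r\le1$. Lemma \ref{le6} applies with $B_0=0$ and $B=-\varphi$, for which $[B,V(r)]=-2rv^2$. With $V=V_1-v^2$ it gives
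\[
F(V)=F(u)+\gamma\int v^2 .
\]
Replace $u$ by $au$ and compare the coefficients of $a^2$. This yields $-\frac12\cT_2(V_1)=-\frac12\cT_2(u)+\gamma\int v^2$. Subtracting, we obtain
\begin{equation}\label{rem}
F(u)+\tfrac12\cT_2(u)=\cT(V_1,v^2)-\tfrac12\cT_2(v^2)+\sum_{n\ge3}\frac{(-1)^{n+1}}n\cT_n(V).
\end{equation}

\smallskip
\noindent{\bf 4.} \emph{The traces.} Let $n\ge3$ and $W_l=V$ in \eqref{rep}. Insert $\Pi+\Pi^\perp$ after the first factor and before the last one.

If $\Pi^\perp$ is chosen twice, the first and last factors have $\fS_2$ norm $O(\cN)$ by \eqref{W1}. Otherwise $\Pi$ is adjacent to a middle factor. Since $\Pi\Gamma=\Pi\Gamma'$, this factor and the two end factors have $\fS_3$ norm $O(\cN)$ by \eqref{W3}. In both cases the remaining factors have norm $O(\eps)$. Thus
\[
|\cT_n(V)|\le nC^n\eps^{n-2}\cN^2 .
\]
For the first two terms of \eqref{rem}, insert $\Pi+\Pi^\perp$ between the two factors of \eqref{rep}. With $\Pi^\perp$, use the $\fS_2$ bounds in \eqref{W1} and \eqref{W2}. With $\Pi$, use the $\fS_1$ bound in \eqref{W2} and the operator norm of the other factor. Both contributions are $O(\eps\cN^2)$.
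\end{proof}

\subsection{The quadratic term}
Below, $d\mu$ is Lebesgue measure in the complex plane.
\begin{lem}\label{le9}
If $\lambda$ is larger than an absolute constant, then
\[
-\frac12\int_\Sigma\re\cT_2(u)\,d\alpha\,d\mu\sim\|u\|_{\Hc}^2,
\]
and the left hand side is nonnegative.
\end{lem}
\begin{proof}
We have $-\frac12\cT_2(u)=\int m(\zeta)|\hat u|^2d\zeta$, where $m(\zeta)=-\frac12\int\Delta(\zeta_1,\zeta_1+\zeta)\,d\zeta_1$. We may discard the null set where $\xi\eta=0$. Put
\begin{gather*}
A(\xi_1)=\xi_1^2-2i\alpha\xi_1+\mu,\qquad n(A)=(1-e^{2\pi\lambda A})^{-1},\\
D=p(\zeta_1+\zeta)-p(\zeta_1)=i\eta+2\xi\xi_1+\xi^2,\qquad\Phi=\frac1{\xi^2+(\sigma-2i\xi_1)^2}.
\end{gather*}
For any bounded, rapidly decaying $H$, a change of variables gives
\begin{equation}\label{shift}
\int\frac{H(\xi_1+\xi)-H(\xi_1)}D\,d\xi_1=-2\int H(\xi_1)\Phi\,d\xi_1 .
\end{equation}
We use partial fractions, the symmetric sum $\frac1{2\pi\lambda}\sum_{q_1}(iq_1+A)^{-1}=\frac12-n(A)$, and \eqref{shift}. The result is
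\[
m=\frac1{2\pi}\int\sum_j\kappa_j\,n(A(\xi_1)+3j)\,\Phi\,d\xi_1=m_0+\frac1{2\pi}\int e(A(\xi_1))\Phi\,d\xi_1 .
\]
Here $e(A)=\sum_j\kappa_je_0(A+3j)$ with $e_0(A)=n(A)-\mathbf 1_{\re A<0}$, and
\[
m_0=\frac1{2\pi}\int_{-\beta}^\beta\Phi\,d\xi_1=\frac1{8\pi\xi}\log\frac{\sigma^2+(2\beta+\xi)^2}{\sigma^2+(2\beta-\xi)^2}\ge0 .
\]
One computes $\int_\R m_0\,d\alpha=\frac14\min(1,2\beta/|\xi|)$. Since $m_0$ does not depend on $\nu$, it follows that $\int_\Sigma m_0\sim\langle\xi\rangle^{-1}$. It remains to prove
\begin{equation}\label{err}
\int_\Sigma|m-m_0|\,d\alpha\,d\mu\lesssim\lambda^{-1}\langle\xi\rangle^{-1}.
\end{equation}

The function $e_0$ has period $i/\lambda$, and $|e_0(A)|=|e^{\pm2\pi\lambda A}-1|^{-1}$ for $\pm\re A>0$. Its integral in modulus over one period strip is $O(\lambda^{-2})$. Also $\re A(\xi_1)\ge\xi_1^2/2$ when $|\xi_1|\ge2$. So, uniformly in $\alpha$,
\[
\int|e(A(\xi_1))|\,d\mu\lesssim\lambda^{-1}e^{-\xi_1^2}.
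\]
If $|\xi|>1/8$, then
\[
\int|\Phi|\,d\sigma\lesssim\frac1{|\xi|}\Big(1+\log_+\frac{|\xi|}{\big||\xi|-2|\xi_1|\big|}\Big),
\]
and integrating against $e^{-\xi_1^2}$ gives \eqref{err}. If $|\xi|\le1/8$, then $|\Phi|\lesssim\langle\sigma\rangle^{-2}$ outside the box $|\sigma|\le1$, $|\xi_1|\le1/2$. That part is again acceptable.

Inside the box we use \eqref{shift} with $H(\xi_1)=\mathbf 1_{|\xi_1|\le1/2}\,e(A(\xi_1))$. On the strip $-2\le\re A\le-3/4$, the function $e$ is holomorphic and $|e|+|e'|\lesssim\lambda^{-1}$. Moreover $A(\xi_1+\xi)=A(\xi_1)+D-iq$, and $iq$ is a period of $e$. Thus the quotient in \eqref{shift} is $O(\lambda^{-1})$ when both $\xi_1$ and $\xi_1+\xi$ lie in $[-1/2,1/2]$. The set where exactly one of them does has measure $2|\xi|$, and $|D|\ge|\xi|/2$ there. So the integral in $\xi_1$ is $O(\lambda^{-1})$. Since $|\sigma|\le1$ confines $\alpha$ to an interval of length one, \eqref{err} follows.
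\end{proof}

\subsection{Proof of Proposition \ref{pro3}}\label{sub45}
Let $\lambda$ be large and finite, and define
\[
\mathcal F(u)=\int_\Sigma\re F(u)\,d\alpha\,d\mu .
\]
By Lemmas \ref{le8} and \ref{le9} and by \eqref{Nint}, we have $C^{-1}\eps^2\le\mathcal F(u)\le C\eps^2$ when $\eps=\|u\|_{\Hc}$ is below an absolute constant. By Lemma \ref{le7}, $\mathcal F$ is conserved as long as this smallness holds. A continuity argument proves the proposition for $\lambda<\infty$.

We now return to the normalization \eqref{KP2}. The following stability estimate will also be used in Section \ref{sec6}.

\begin{lem}\label{le10}
Let $Z$ be real, with $Z,Z_t,\partial_x^{-1}Z\in C([0,T];H^\infty(\M_\lambda))$, and let
\[
E=Z_t+Z_{xxx}+ZZ_x+\partial_x^{-1}Z_{yy}.
\]
The smooth solution with $u(0)=Z(0)$ satisfies
\[
\|u-Z\|_{L^\infty_TL^2}\le e^{T\|Z_x\|_{L^\infty}}\|E\|_{L^1_TL^2}.
\]
\end{lem}
\begin{proof}
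For $w=u-Z$ we have $\frac d{dt}\|w\|_2^2=-\int Z_xw^2-2\int Ew$. Apply Gronwall's lemma.
\end{proof}

Fix $\chi_0\in C_c^\infty(-1,1)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $[-1/2,1/2]$. Given a smooth solution $u$ on $\R^2$, regard $Z=\chi_0(y/\lambda)u$ as a function on $\M_\lambda$. Its error $E$ tends to zero in $L^1_TL^2$ as $\lambda\to\infty$. Moreover $\|Z(t)\|_{\Hc}\le\|u(t)\|_{\Hc}$, with equality in the limit. Apply the proposition on $\M_\lambda$ to the datum $Z(0)$, use Lemma \ref{le10}, and let $\lambda\to\infty$. This proves the case of $\R^2$. Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$.\qed

\section{Proof of Theorem \ref{theo1}}\label{sec5}
The scaling \eqref{scaling} maps solutions on $\R\times\T$ to solutions on $\M_{K^2}$, and it preserves $\R^2$. We take $K$ dyadic. We have
\[
\|\phi^K\|_{\Hc}^2=\int\frac{|\hat\phi(\zeta)|^2}{(K^2+\xi^2)^{1/2}}\,d\zeta=:\|\phi\|_{(K)}^2,
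\]
and this tends to zero as $K\to\infty$ for each $\phi\in\Hc$. By time reversal it suffices to consider $t\ge0$.

\smallskip
\noindent\emph{Uniqueness.} Let two solutions agree at time $t_0$, and write them as
\[
u_i=U(t-t_0)u(t_0)+w_i,\qquad w_i(t_0)=0 .
\]
The $2$-variation on $[t_0,t_0+\delta]$ of a continuous function of finite $2$-variation tends to zero with $\delta$. Otherwise there would be infinitely many disjoint intervals carrying a fixed amount of variation. By dominated convergence in $N$, the norm of $w_i$ in $Y([t_0,t_0+K^{-3}])$ tends to zero as $K\to\infty$. After translation and scaling, both solutions are therefore small in $X$. By Corollary \ref{coro1} they agree on $[t_0,t_0+K^{-3}]$. Uniqueness follows by connectedness.

Smooth solutions belong to our uniqueness class, since for them $\partial_x(u^2)$ is locally integrable in time with values in $\dot H^{-1/2,0}$.

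\smallskip
\noindent\emph{Existence and dependence on the data.} For $K^2\ge\lambda_0$, let $O_K$ be the open set of $\phi\in H^{s,0}$ such that
\[
\|\phi\|_{(K)}<\min(\delta_*,\delta_s/C_*).
\]
These sets increase and cover $H^{s,0}$. When $s>-1/2$, each bounded set is contained in one of them.

By Proposition \ref{pro3}, a smooth solution with datum in $O_K$ satisfies $\|u(t)\|_{(K)}\le\delta_s$ for all $t$. Hence Corollary \ref{coro1} applies to $u^K$ on every interval $[j,j+1]$. We iterate it over the finitely many intervals which correspond to $[0,T]$. This shows that $\phi\mapsto u-U(\cdot)\phi$ is Lipschitz into $Y^s([0,T])$ on bounded sets of smooth data in $O_K$. By density and Proposition \ref{pro2}, this map extends to $O_K$ with the same Lipschitz bounds, and the extension provides the required solutions.

\smallskip
\noindent\emph{Uniform bounds.} Let $\phi\in O_K$. By Proposition \ref{pro3} and passage to the limit,
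\[
\|u(t)\|_{(K')}\le C_*\|\phi\|_{(K')}\qquad\text{for all $t$ and all dyadic }K'\ge K .
\]
In particular $u$ is bounded in $\Hc$. For $-1/2<s<0$ we have
\[
\sum_{K'\ge K}\frac{K'^{\,2s+1}}{(K'^2+\xi^2)^{1/2}}\sim(K+|\xi|)^{2s},
\]
and therefore $\|u(t)\|_{H^{s,0}}\lesssim K^{|s|}\|\phi\|_{H^{s,0}}$. Since $\|\phi\|_{(K)}\lesssim K^{-s-1/2}\|\phi\|_{H^{s,0}}$, we can take $K\sim(1+\|\phi\|_{H^{s,0}})^{2/(2s+1)}$. This gives \eqref{unif} and completes the proof of Theorem~\ref{theo1}.\qed

\section{Proof of Theorem \ref{theo2}}\label{sec6}
As in \cite{Ca}, the mechanism is the creation of low frequencies. We let it act for a long time in the KdV equation. We then use a small dispersion approximation in $y$ and rescale, in the spirit of \cite{CCT}.

Fix a real $w_0\ne0$ with $\hat w_0\in C_c^\infty(\R\setminus\{0\})$. For $a\in[0,1]$, let $w^a$ solve
\[
w_t+w_{xxx}+ww_x=0,\qquad w(0)=aw_0,
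\]
and set $w=w^1$. These solutions are global, bounded in $H^1$, and smooth in $a$ with values in $C([0,T];H^\infty)$ \cite{KPV}. By Duhamel's formula, the same smoothness holds for $\partial_x^{-1}w^a$.

\begin{lem}\label{le11}
There is $c>0$ such that $|\hat w(T,\xi)|\gtrsim1$ whenever $T\ge1$ and $c/2\le T|\xi|\le c$.
\end{lem}
\begin{proof}
Let $b(t,\xi)$ be the Fourier transform of $w^2$. The identity
\[
\partial_t(w^2)+\partial_x\big((w^2)_{xx}-3w_x^2+\tfrac23w^3\big)=0
\]
and the $H^1$ bound give $|\partial_tb|\le C|\xi|$ for $|\xi|\le1$. If $c$ is small, it follows that $|b(t,\xi)-\|w_0\|_2^2|\le\frac14\|w_0\|_2^2$ for $0\le t\le T$ and $T|\xi|\le c$. Also $\hat w_0(\xi)=0$ there, so
\[
\hat w(T,\xi)=-\frac{i\xi}2\int_0^Te^{i(T-t)\xi^3}b(t,\xi)\,dt .
\]
As $T|\xi|^3\le c^3$, we conclude that $|\hat w(T,\xi)|\ge\frac14T|\xi|\,\|w_0\|_2^2$.
\end{proof}

Fix $T\ge1$. For $1\le R\le\lambda$, define on $\M_\lambda$
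\[
Z(t,x,y)=w^{\chi_0(y/R)}(t,x).
\]
Its error in \eqref{KP2} is $\partial_x^{-1}Z_{yy}$, of norm at most $C_TR^{-3/2}$ in $L^1_TL^2$. Let $u$ be the smooth solution with datum $\chi_0(y/R)w_0(x)$. By Lemmas \ref{le10} and \ref{le11}, when $R$ is large depending on $T$,
\[
\int_{c/2\le T|\xi|\le c}|\hat u(T,\zeta)|^2d\zeta\gtrsim\frac RT .
\]
Take $K\ge T$, with $\lambda=K^2$ for the cylinder and $\lambda=\infty$ for the plane. Let $\tilde u$ be the solution on $\M$ such that $\tilde u^K=u$. Then
\[
\|\tilde u(0)\|_{H^{s,0}}^2\lesssim K^{2s+1}R,\qquad\|\tilde u(TK^{-3})\|_{H^{s,0}}^2\gtrsim K^{2s+1}R\,T^{-2s-1}.
\]
We choose $R=T^{s+1/2}K^{-2s-1}$, which tends to infinity with $K$. The constraint $R\le\lambda$ is void on the plane, and it holds on the cylinder if $s\ge-3/2$. The two bounds become $T^{s+1/2}$ and $T^{-s-1/2}$. Letting $T\to\infty$, with $K$ large depending on $T$, proves the theorem in these cases.

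It remains to treat the cylinder with $s<-3/2$. Here we take the solution $\tilde u=K^2w(K^3t,Kx)$, which is independent of $y$. It satisfies $\|\tilde u(0)\|_{H^{s,0}}\lesssim K^{s+3/2}$. Lemma \ref{le11} with $T=K$ gives $\|\tilde u(K^{-2})\|_{H^{s,0}}\gtrsim K$. Letting $K\to\infty$ completes the proof of Theorem~\ref{theo2}.\qed

\end{document}
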